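\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\SL}{\mathrm{SL}}
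\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Non-uniruled moduli spaces in characteristic $p$]{Ordinary cusp forms and non-uniruled moduli spaces: polarized abelian surfaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we show that the moduli space of $(1,d)$-polarized abelian surfaces in characteristic $p$ is not uniruled, and has no rationally chain connected proper model, for all $d$ outside a set of density zero. We allow $p=2$ and $p\mid d$. We also show that $\ov M_{1,n}$ is not uniruled in characteristic $p\geq 11$ when $n\geq 4\sqrt p+1$, which improves the linear bound of Sawin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over $\BC$, the moduli space of abelian surfaces with a polarization of type $(1,d)$ is unirational for various small $d$, cf.\ Gross--Popescu \cite{GP}. Gritsenko \cite{G1} proved that this is exceptional. By lifting Jacobi forms to paramodular cusp forms of weight $3$, he showed that the geometric genus is positive for all but twenty values of $d$. For large prime $d$ the space is of general type, cf.\ Sankaran \cite{San}.

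In characteristic $p$, neither property excludes unirationality, since a parametrization may be inseparable, cf.\ Shioda \cite{Sh}. There are instead obstructions coming from the $p$-adic size of Frobenius eigenvalues, due to Ekedahl \cite{Ek} and Esnault \cite{Es}; see also \cite{PZ} for varieties with trivial canonical bundle. Sawin \cite{Saw} used such an obstruction to prove that the moduli space $\ov M_{1,n}$ of pointed curves of genus one is not uniruled for $n\geq p\geq 11$. His paper is the closest predecessor of this one. Here we treat the threefolds of Gritsenko, in all characteristics, and we improve Sawin's bound.

\subsection{The main result}
Let $p$ be a prime and let $\BF=\ov{\BF}_p$. For $d\geq 1$, write $d=p^vd'$ with $p\nmid d'$. Let $A_d$ be the coarse moduli space over $\BF$ of abelian surfaces with a polarization $\lambda$ of degree $d^2$ such that the prime-to-$p$ part of $\ker\lambda$ is isomorphic to $(\BZ/d')^2$. When $p\nmid d$, this is the irreducible threefold of $(1,d)$-polarized abelian surfaces. When $p\mid d$, it may be reducible.

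\begin{question}
Does Gritsenko's phenomenon persist in each characteristic $p$? That is, for fixed $p$, does $A_d$ fail to be unirational for infinitely many $d$, or for most $d$?
\end{question}

The answer is yes, in a stronger form.

\begin{theorem}\label{thm:main}
Let $p$ be any prime, and let $M_p=\prod_{0\leq t<2\sqrt p}(4p-t^2)$. Suppose that $d$ has a prime factor $\ell\equiv-1 \bmod M_p$. Let $V$ be an irreducible component of $A_d$, and let $\Omega$ be an algebraic closure of $\BF(V)$.
\begin{enumerate}
\item The variety $V$ is not uniruled. In particular it is not unirational.
\item Let $\ov V$ be any proper variety birational to $V$. There is no closed subset $D\subsetneq \ov V$ such that $\CH_0(\ov V_\Omega)_\BQ$ is generated by points of $D_\Omega$. In particular $\ov V_\Omega$ is not rationally chain connected.
\end{enumerate}
The integers $d$ which satisfy the hypothesis form a set of natural density one.
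\end{theorem}

Inseparable maps are allowed in (i).

\subsection{The role of ordinary forms}
We call a normalized Hecke eigenform $g$ \emph{$p$-ordinary} if $a_p(g)$ is a unit at some prime above $p$. Theorem \ref{thm:main} combines a geometric statement with an existence statement.

\begin{theorem}\label{thm:geo}
Suppose that, for some divisor $M$ of $d'$, there is a $p$-ordinary newform of weight $4$ for $\Gamma_0(M)$ with root number $-1$. Then \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:main} hold for every irreducible component of $A_d$.
\end{theorem}

\begin{theorem}\label{thm:exist}
For every prime $\ell\equiv -1\bmod M_p$, there is a $p$-ordinary newform of weight $4$ for $\Gamma_0(\ell)$ with root number $-1$.
\end{theorem}

Theorem \ref{thm:geo} also applies to small $d$. For instance, in characteristics $2$ and $3$ it applies to all multiples of $13$, cf.\ Remark \ref{rem:13}.

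The proof of Theorem \ref{thm:geo} does not compute the cohomology of $A_d$. We show that if the reduction of a variety is uniruled, then the expansion coefficients $a(\nu)$ of any canonical form on it satisfy $a(p^j\nu)\to0$ $p$-adically (Proposition \ref{prop:crit}). This combines the decomposition of correspondences of Bloch--Srinivas \cite{BS}, applied to slopes as by Esnault \cite{Es}, with Katz's crystalline interpretation of the Atkin--Swinnerton-Dyer congruences \cite{Ka}. We then exhibit a Gritsenko lift whose Fourier coefficients violate this condition. Theorem \ref{thm:exist} comes from the Eichler--Selberg trace formula, read modulo $p$.

\subsection{Pointed curves of genus one}
Sawin's precise bound is that $\ov M_{1,n}$ is not uniruled for $p>11$ and $n\geq p-2$, and for $p=11$ and $n\geq11$, cf.\ \cite[\S3]{Saw}. By varying the weight instead of the level in the trace formula, we obtain the following bound. It is stronger for every $p\geq23$.

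\begin{theorem}\label{thm:M1n}
Let $p\geq 11$. Then $\ov M_{1,n}$ is not uniruled in characteristic $p$ for $n\geq 2\lfloor 2\sqrt p\rfloor+1$.
\end{theorem}

\subsection{What remains open}
Both results are weaker than what is known over $\BC$. We do not prove that the exceptional set of $d$ in Theorem \ref{thm:main} is finite. We also do not obtain a bound independent of $p$ in Theorem \ref{thm:M1n}.

\subsection{Notation}
We write $W$ for the Witt ring of $\BF$, with Frobenius $\sigma$ and fraction field $K$. Varieties are integral, and irreducible components carry their reduced structure. We put $e(x)=\exp(2\pi ix)$, and we write $\ep(g)$ for the root number of a newform $g$. If $-D$ is a negative discriminant, then $H(D)$ denotes the Hurwitz class number. It is a positive element of $\frac16\BZ$, and it is an integer unless $D$ is $3$ or $4$ times a square.

\section{The setting}

\subsection{The class of the generic point}
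We isolate a birational property which implies both conclusions of Theorem \ref{thm:main}.

\begin{definition}
Let $V$ be a variety of positive dimension over $\BF$. Let $\Omega$ be an algebraic closure of $\BF(V)$, and let $\eta_V\in V(\Omega)$ be the tautological point. We call $V$ \emph{$0$-essential} if, for every dense open $V^\circ\subset V$, the class $[\eta_V]$ is non-zero in $\CH_0(V^\circ_\Omega)_\BQ$.
\end{definition}

It suffices to test arbitrarily small $V^\circ$, so the property depends only on $\BF(V)$.

\begin{lemma}\label{lem:ess}
\leavevmode
\begin{enumerate}
\item Let $h\colon Y\dashrightarrow V$ be dominant and generically finite. If $V$ is $0$-essential, then so is $Y$. The converse holds if $h$ is purely inseparable.
\item A $0$-essential variety satisfies \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:main}.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After shrinking, $h$ is finite and flat, and every dense open of $Y$ contains the preimage of a dense open of $V$. The first assertion follows from $h_*[\eta_Y]=[\eta_V]$. The second follows from $h^*[\eta_V]=\deg(h)[\eta_Y]$.

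(ii) If $V$ is uniruled, there is a dominant generically finite map $T\times\mathbb A^1\dashrightarrow V$. The variety $T\times \mathbb A^1$ is not $0$-essential, since each of its $\Omega$-points is a principal divisor on an affine line. Hence $V$ is not $0$-essential, by (i). If $\CH_0(\ov V_\Omega)_\BQ$ is generated by points of $D_\Omega$, then $\CH_0((\ov V\setminus D)_\Omega)_\BQ=0$, and again $V$ is not $0$-essential. Finally, if $\ov V_\Omega$ is rationally chain connected, then $\CH_0(\ov V_\Omega)_\BQ$ is generated by any $\BF$-point.
\end{proof}

\section{Expansion coefficients of canonical forms}\label{sec:crit}

\subsection{The criterion}\label{ss:data}
We fix the following data.
\begin{itemize}
\item A smooth projective $W$-scheme $X$ with geometrically connected fibers of dimension $n\geq2$.
\item An open subscheme $U\subset X$ with $U_\BF\neq\emptyset$, and a finite \'etale surjection $f\colon U\to\CV$ onto a separated Deligne--Mumford stack of finite type over $W$. We assume that the coarse moduli space $V$ of $\CV_\BF$ is a scheme. It is then a variety.
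\item A form $\omega\in H^0(X_K,\Omega^n)$ which descends to $\CV_K$. This means that $\pr_1^*\omega=\pr_2^*\omega$ on $R_K$, where $R=U\times_\CV U$.
\item A point $x\in X(W)$, not necessarily in $U$, and formal coordinates $t_1,\dots,t_n$ of $X$ along $x$.
\end{itemize}
We expand $\omega$ along $x$ as
\[
\omega=\sum_{\nu\in\BZ_{>0}^n}a(\nu)\,t^\nu\,\frac{dt}{t},\qquad \frac{dt}t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n},\qquad a(\nu)\in K .
\]

\begin{proposition}\label{prop:crit}
If $V$ is not $0$-essential, then $\lim_{j\to\infty}a(p^j\nu)=0$ in $K$ for every $\nu$.
\end{proposition}

For the rest of this section, we assume that $V$ is not $0$-essential.

\subsection{The correspondence}
Both projections $R\to U$ are finite \'etale of degree $\delta=\deg f$. In particular $R\to U\times_W X$ is finite. Let $Z$ be the closure in $X\times_WX$ of the push-forward of $[R]$. This is a cycle of codimension $n$ whose components are flat over $W$. Let $Z_K$ be its generic fiber and $Z_\BF$ its specialization. Over $U_\BF\times X_\BF$, the cycle $Z_\BF$ is the push-forward of $[R_\BF]$.

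\begin{lemma}\label{lem:dec}
There is a divisor $D\subset X_\BF$ such that $Z_\BF=Z_1+Z_2$ in $\CH^n(X_\BF\times X_\BF)_\BQ$, with $Z_1$ supported on $D\times X_\BF$ and $Z_2$ supported on $X_\BF\times D$.
\end{lemma}

\begin{proof}
The morphism $h\colon U_\BF\to V$ is finite and surjective. Let $\Omega$ be an algebraic closure of $\BF(X_\BF)$, hence also of $\BF(V)$, and let $u\in U(\Omega)$ be the tautological point. By assumption there is a dense open $V^\circ$ with $[\eta_V]=0$ in $\CH_0(V^\circ_\Omega)_\BQ$. We may assume that $h$ is flat over $V^\circ$. Put $U^\circ=h^{-1}(V^\circ)$.

The fiber of $\pr_1\colon R\to U$ over $u$ is the reduced set of pairs consisting of a point $u'\in U(\Omega)$ and an isomorphism $f(u)\simeq f(u')$. Hence the restriction of $Z_\BF$ to $\{u\}\times X_\Omega$ is
\[
Z(u)=\#\Aut(f(u))\cdot\sum_{h(u')=\eta_V}[u'].
\]
In the flat pull-back $h^*[\eta_V]$, each of these points $u'$ has the same multiplicity, namely the inseparable degree of $h$. Thus $Z(u)$ is a rational multiple of $h^*[\eta_V]$, and it vanishes in $\CH_0(U^\circ_\Omega)_\BQ$.

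We conclude as in \cite{BS}. Algebraic field extensions induce injections on Chow groups with rational coefficients. So the restriction of $Z_\BF$ to $\operatorname{Spec}\BF(X_\BF)\times U^\circ$ vanishes. Therefore its restriction to $U'\times U^\circ$ vanishes for some dense open $U'\subset X_\BF$. Choose a divisor $D$ containing the complements of $U'$ and $U^\circ$, and apply the localization sequence.
\end{proof}

\subsection{Slopes}
Let $\Lambda=H^n_\dR(X/W)=H^n_\cris(X_\BF/W)$, with its $\sigma$-linear Frobenius $\varphi$. We regard $\omega$ as an element of the isocrystal $\Lambda_K=H^n_\dR(X_K)$.

\begin{lemma}\label{lem:slope}
The class $\omega$ lies in the part of $\Lambda_K$ with slopes $\leq n-1$.
\end{lemma}

\begin{proof}
Let correspondences act by $Z^*\alpha=\pr_{1*}([Z]\cup\pr_2^*\alpha)$. The class $Z_K^*\omega$ is a regular $n$-form on $X_K$. Its restriction to $U_K$ is the trace of $\pr_2^*\omega=\pr_1^*\omega$ along $\pr_1\colon R_K\to U_K$. Hence $Z_K^*\omega=\delta\omega$.

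The de Rham class of $Z_K$ corresponds to the crystalline class of $Z_\BF$, cf.\ \cite{GM}. It therefore suffices to show that the images of $Z_1^*$ and $Z_2^*$ on $\Lambda_K$ have slopes $\leq n-1$.

By \cite{dJ}, there is a smooth projective $\widetilde D$ of pure dimension $n-1$ with a surjection onto $D$. Since we use rational coefficients, $Z_1$ and $Z_2$ are push-forwards of cycles on $\widetilde D\times X_\BF$ and $X_\BF\times\widetilde D$. So $Z_1^*$ factors through the isocrystal $H^{n-2}_\cris(\widetilde D/W)_K(-1)$, and $Z_2^*$ factors through $H^n_\cris(\widetilde D/W)_K$. The slopes of $H^i_\cris$ of a smooth projective variety of dimension $m$ are at most $\min(i,m)$. Hence both isocrystals have slopes $\leq n-1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:crit}}
After scaling we may assume $\omega\in H^0(X,\Omega^n_{X/W})$. An $n$-form $\sum b(\mu)t^\mu\,dt/t$ over $W[[t_1,\dots,t_n]]$ is exact if and only if $b(\mu)\in\gcd(\mu)W$ for all $\mu$. Restriction to the formal neighborhood of $x$ therefore gives a $W$-linear map
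\begin{equation}\label{eq:exp}
\Lambda\longrightarrow H^n_\dR\big(W[[t_1,\dots,t_n]]/W\big)=\prod_{\mu\in\BZ_{>0}^n}W/\gcd(\mu)W .
\end{equation}
By functoriality of crystalline cohomology, this map carries $\varphi$ to the action of any lift of Frobenius to $W[[t_1,\dots,t_n]]$, cf.\ \cite[\S\S5--6]{Ka}. We use the lift $t_i\mapsto t_i^p$. It sends $b\,t^\mu\,dt/t$ to $p^n\sigma(b)\,t^{p\mu}\,dt/t$.

By Lemma \ref{lem:slope}, the elements $(p^n\varphi^{-1})^s\omega$ tend to $0$ in $\Lambda_K$ as $s\to\infty$. Let $p^c$ kill the torsion of $\Lambda$, and let $N\geq1$. Then there are $s\geq1$ and $\xi\in\Lambda$ such that
\[
p^{ns+c}\,\omega=p^{N+c}\,\varphi^s(\xi)\quad\text{in }\Lambda .
\]
Let $b(\mu)\in W$ represent the components of $\xi$ under \eqref{eq:exp}. For $j\geq s$, comparison of the components of index $p^j\nu$ gives
\[
p^{ns+c}\,a(p^j\nu)\equiv p^{N+c+ns}\,\sigma^s\big(b(p^{j-s}\nu)\big)\pmod{p^j}.
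\]
Hence $a(p^j\nu)\in p^NW$ for all $j\geq N+c+ns$. Since $N$ was arbitrary, the proposition follows. \qed

\section{Moduli of polarized abelian surfaces}

In this section we prove Theorem \ref{thm:geo}. By Lemma \ref{lem:ess}, it suffices to show that the components of $A_d$ are $0$-essential. There are no cusp forms of weight $4$ and level at most $2$, so the hypothesis implies $d'\geq 3$. Until \S\ref{ss:insep} we assume $p\nmid d$.

\subsection{Jacobi forms}
Let $J=J^\cusp_{3,d}$ be the space of Jacobi cusp forms of weight $3$ and index $d$. We write its elements as
\[
\phi(\tau,z)=\sum_{4nd>r^2}c_\phi(n,r)\,e(n\tau+rz).
\]
Let $J_\BZ$ be the subgroup of forms with integral coefficients. We use the following facts.
\begin{itemize}
\item The group $J_\BZ$ is a lattice which spans $J$, cf.\ \cite[\S9]{EZ}.
\item The Hecke operator $T_p$ preserves $J_\BZ$. By its explicit formula \cite[Thm.~4.5]{EZ}, in weight $k$ the difference $c_{T_p\phi}(n,r)-c_\phi(p^2n,pr)$ is $p^{k-2}$ times an integral combination of coefficients of $\phi$. Thus
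\begin{equation}\label{eq:Tp}
c_{T_p\phi}(n,r)\equiv c_\phi(p^2n,pr)\pmod p\qquad(\phi\in J_\BZ).
\end{equation}
\item (Skoruppa--Zagier \cite{SZ}.) As a module over the Hecke operators prime to $d$, the space $J$ is the direct sum over $M\mid d$ of the spans of the newforms of weight $4$ for $\Gamma_0(M)$ with root number $-1$. The summand of level $M$ has multiplicity $\#\{a\geq1: a^2\mid d/M\}$, which is at least one.
\end{itemize}

\begin{lemma}\label{lem:jac}
Under the hypothesis of Theorem \ref{thm:geo}, there are $\phi\in J_\BZ$ and a pair $(n,r)$ such that $c_\phi(p^{2j}n,p^jr)\not\equiv0\bmod p$ for infinitely many $j$.
\end{lemma}

\begin{proof}
If $g$ is the given newform, then $a_p(g)$ is an eigenvalue of $T_p$ on $J$. So $T_p$ is not nilpotent on the finite vector space $J_\BZ/pJ_\BZ$. It therefore acts bijectively, and with finite order, on a non-zero subspace. Hence there are $\phi\in J_\BZ\setminus pJ_\BZ$ and $s\geq1$ with $T_p^s\phi\equiv\phi\bmod p$. Choose $(n,r)$ with $p\nmid c_\phi(n,r)$. By \eqref{eq:Tp}, we have $c_\phi(p^{2j}n,p^jr)\equiv c_\phi(n,r)\bmod p$ whenever $s\mid j$.
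\end{proof}

\subsection{The Gritsenko lift}
The paramodular group $\Gamma_d\subset\mathrm{Sp}_4(\BQ)$ is the stabilizer of the lattice of row vectors $\BZ^3\oplus d^{-1}\BZ$. It contains the principal congruence subgroup $\Gamma(d)$. We write points of the Siegel upper half space $\BH_2$ as $Y=\left(\begin{smallmatrix}\tau&z\\ z&\tau'\end{smallmatrix}\right)$.

\begin{theorem}[Gritsenko \cite{G1,G2}]\label{thm:lift}
For $\phi\in J$, the series
\[
F_\phi(Y)=\sum_{\substack{n,m\geq1\\ 4nmd>r^2}}A(n,r,m)\,e(n\tau+rz+dm\tau'),\qquad
A(n,r,m)=\sum_{a\mid(n,r,m)}a^2\,c_\phi\Big(\frac{nm}{a^2},\frac ra\Big),
\]
is a cusp form of weight $3$ for $\Gamma_d$.
\end{theorem}

For $\phi\in J_\BZ$ it follows that
\begin{equation}\label{eq:ray}
A(p^jn,p^jr,p^j)=\sum_{i=0}^jp^{2i}\,c_\phi\big(p^{2(j-i)}n,\,p^{j-i}r\big)\equiv c_\phi(p^{2j}n,p^jr)\pmod p .
\end{equation}

\subsection{Integral models}\label{ss:models}
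Let $O=\BZ[1/d,e(1/d)]\subset\BC$, and fix an embedding $O\to W$. Let $U$ be the moduli scheme over $O$ of principally polarized abelian surfaces with symplectic level $d$ structure. Let $\CA_d$ be the stack over $O$ of $(1,d)$-polarized abelian surfaces. It is a separated Deligne--Mumford stack, and the coarse moduli space of $\CA_{d,\BF}$ is $A_d$.

For a point $(B,\lambda)$ of $U$, let $P\in B[d]$ be the last vector of the level structure. The polarization $d\lambda$ descends to a polarization of type $(1,d)$ on $B/\langle P\rangle$. This defines a morphism
\[
f\colon U\longrightarrow\CA_d .
\]
It is finite \'etale, since its fibers classify isogenies and level structures of order invertible on the base. It is also surjective. Indeed, if $B'$ is $(1,d)$-polarized, then so is its dual $B'^\vee$. Dividing $B'^\vee$ by a cyclic maximal isotropic subgroup of the kernel of its polarization gives a principally polarized surface, and the dual isogeny gives a preimage of $B'$.

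Over $\BC$, the morphism $f$ sends $\BC^2/(\BZ^2Y+\BZ^2)$ to $\BC^2/(\BZ^2Y+(\BZ\oplus d^{-1}\BZ))$. It is therefore the natural map $\Gamma(d)\backslash\BH_2\to[\Gamma_d\backslash\BH_2]$.

We use the following results of Faltings--Chai \cite[Ch.~IV, \S\S5--6, and Ch.~V, \S\S1, 5]{FC}. They hold in all residue characteristics prime to $d$, including $2$.
\begin{enumerate}
\item For a suitable smooth cone decomposition, the toroidal compactification $X$ of $U$ is smooth and projective over $O$. Its fibers are geometrically connected, and $U$ is dense in each of them.
\item A three-dimensional cone of the decomposition determines a section $x$ of $X$. Formal coordinates along $x$ are given by $t_i=e(\tr(T_iY)/d)$, where $T_1,T_2,T_3$ is the basis of the lattice of half-integral symmetric matrices which is dual to the generators of the cone.
\item If $F$ is a cusp form of weight $3$ for $\Gamma(d)$ with rational Fourier coefficients, then $(2\pi i)^3F\,d\tau\wedge dz\wedge d\tau'$ is a regular $3$-form on $X$ over $\BQ(e(1/d))$. Its expansion along $x$ is given by the Fourier expansion of $F$.
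\end{enumerate}
For a positive definite half-integral $T$, define $\nu(T)\in\BZ^3$ by $d\cdot T=\sum_i\nu_i(T)T_i$, so that $e(\tr(TY))=t^{\nu(T)}$. The generators of the cone are non-zero positive semi-definite matrices, so $\nu(T)\in\BZ_{>0}^3$. Clearly $\nu(p^jT)=p^j\nu(T)$.

\subsection{The case $p\nmid d$}\label{ss:sep}
Take $\phi$ and $(n,r)$ as in Lemma \ref{lem:jac}, and let $\omega$ be the $3$-form on $X$ attached to $F_\phi$. Since $F_\phi$ has weight $3$ for $\Gamma_d$, the form $\omega$ is $\Gamma_d$-invariant. So its two pull-backs to $U\times_{\CA_d}U$ agree over $\BC$, and hence over $\BQ(e(1/d))$. After base change to $W$, we are in the situation of \S\ref{ss:data} with $V=A_d$.

We have $(2\pi i)^3d\tau\wedge dz\wedge d\tau'=\kappa\,dt/t$ for some $\kappa\in\BQ^\times$. Let $T=\left(\begin{smallmatrix}n&r/2\\ r/2&d\end{smallmatrix}\right)$, which is positive definite. The expansion coefficients of $\omega$ along $x$ satisfy
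\[
a\big(p^j\nu(T)\big)=\kappa\,A(p^jn,p^jr,p^j).
\]
By \eqref{eq:ray} and Lemma \ref{lem:jac}, this is $\kappa$ times a $p$-adic unit for infinitely many $j$. So it does not tend to zero, and $A_d$ is $0$-essential by Proposition \ref{prop:crit}.

\subsection{The case $p\mid d$}\label{ss:insep}
Let $V$ be an irreducible component of $A_d$. The condition on the prime-to-$p$ part of $\ker\lambda$ is open and closed. By Norman--Oort \cite{NO}, $V$ therefore has dimension $3$ and its generic point is ordinary.

Let $(B,\lambda)$ be an ordinary geometric point of $V$, and let $C$ be the identity component of $\ker\lambda$. Since $\ker\lambda$ is self-dual, $C$ is of multiplicative type and has order $p^v$. The Weil pairing is trivial on $C$, because its restriction is a homomorphism from $C$ to the \'etale group scheme dual to $C$. Hence $\lambda$ descends to a polarization $\lambda'$ on $B'=B/C$, cf.\ \cite[\S23]{Mu}. This polarization has type $(1,d')$.

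Only finitely many $(B,\lambda)$ give the same $(B',\lambda')$. Indeed, multiplication by $p^v$ on $B$ factors as $B\to B'\to B$. The kernel of the second map determines $B$, the first map, and $\lambda$. This kernel lies in $B'[p^v]$, which has finitely many subgroup schemes because $B'$ is ordinary.

The subgroups $C$ form a finite flat subgroup scheme over a dense open substack of the reduced moduli stack lying over $V$. Let $V'$ be the coarse moduli space of this substack. It maps by a finite universal homeomorphism onto a dense open of $V$. The construction above gives a quasi-finite morphism $V'\to A_{d'}$, which is dominant since both sides have dimension $3$. By \S\ref{ss:sep}, the variety $A_{d'}$ is $0$-essential. By Lemma \ref{lem:ess}(i), so are $V'$ and $V$. This completes the proof of Theorem \ref{thm:geo}. \qed

\section{Ordinary newforms of weight four}

\subsection{Trace formulas}
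Let $\ell>4p$ be a prime. Since $S_4(\SL_2(\BZ))=0$, the space $S_4(\Gamma_0(\ell))$ has a basis of newforms $g$. The Eichler--Selberg trace formula (cf.\ \cite{Hij}) reads
\begin{equation}\label{eq:ES}
\sum_ga_p(g)=-\frac12\sum_{t^2<4p}(t^2-p)\,H(4p-t^2)\left(1+\Big(\frac{t^2-4p}{\ell}\Big)\right)-2 .
\end{equation}
In the trace formula twisted by the Fricke involution, only the term $t=0$ occurs when $\ell>4p$. It gives
\begin{equation}\label{eq:SZ}
\sum_g\ep(g)\,a_p(g)=\frac p2\,H(4p\ell),
\end{equation}
cf.\ \cite[\S2]{SZ}, and see \cite[\S2]{Zu} for this form of the formula.

\subsection{Proof of Theorem \ref{thm:exist}}
Let $\ell\equiv-1\bmod M_p$. Then $\ell>4p$, since $M_p\geq4p(4p-1)$. For $t^2<4p$, the Kronecker symbol $\big(\frac{t^2-4p}{\cdot}\big)$ is an odd Dirichlet character whose modulus $4p-t^2$ divides $M_p$. It therefore takes the value $-1$ at $\ell$. So the right hand side of \eqref{eq:ES} equals $-2$. Subtracting \eqref{eq:SZ} and dividing by $2$, we find
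\begin{equation}\label{eq:minus}
\sum_{\ep(g)=-1}a_p(g)=-1-\frac p4\,H(4p\ell).
\end{equation}

We claim that the right hand side is a $p$-adic unit. For odd $p$ this is clear, since $H(4p\ell)$ is an integer. For $p=2$ we have $\ell\equiv7\bmod 8$, and $H(8\ell)$ is the class number of $\BQ(\sqrt{-2\ell})$. By the theorem of R\'edei--Reichardt \cite{RR}, this class number is divisible by $4$ when $\ell\equiv\pm1\bmod8$. So \eqref{eq:minus} is odd, which proves the claim.

Fix a prime above $p$ in the ring of algebraic integers. Some summand on the left of \eqref{eq:minus} is a unit at this prime. \qed

\begin{remark}\label{rem:13}
The two formulas also apply to other primes $\ell>4p$. Take $\ell=13$. For $p=2$, the right hand sides of \eqref{eq:ES} and \eqref{eq:SZ} are $-4$ and $6$. For $p=3$, they are $-2$ and $12$. The sum of $a_p(g)$ over the forms with $\ep(g)=-1$ is thus $-5$, resp.\ $-7$. Hence Theorem \ref{thm:geo} applies in characteristics $2$ and $3$ whenever $13\mid d$.
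\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}
A prime $\ell\equiv-1\bmod M_p$ is different from $p$. So (i) and (ii) follow from Theorem \ref{thm:exist} and Theorem \ref{thm:geo}, with $M=\ell$.

Let $S$ be a finite set of primes $\ell\equiv-1\bmod M_p$. The integers divisible by no element of $S$ have density $\prod_{\ell\in S}(1-1/\ell)$. By Dirichlet's theorem, the sum of $1/\ell$ over all primes $\ell\equiv-1\bmod M_p$ diverges. Hence this product can be made arbitrarily small, and the integers which fail the hypothesis have density zero. \qed

\section{Proof of Theorem \ref{thm:M1n}}

\subsection{Ordinary forms of level one}
Let $p\geq11$ and $m=\lfloor2\sqrt p\rfloor$.

\begin{proposition}\label{prop:weights}
Among any $m$ consecutive even weights $k\geq4$, there is one for which $S_k(\SL_2(\BZ))$ contains a $p$-ordinary eigenform.
\end{proposition}

\begin{proof}
For even $k\geq4$, the Eichler--Selberg trace formula reads
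\[
\tr\big(T_p\mid S_k(\SL_2(\BZ))\big)=-\frac12\sum_{t^2<4p}P_k(t,p)\,H(4p-t^2)-1,
\]
where $P_k(t,p)$ is the coefficient of $y^{k-2}$ in $(1-ty+py^2)^{-1}$. We have $P_k(t,p)\equiv t^{k-2}\bmod p$, and the class numbers are $p$-integral. Put $w_1=H(4p-1)+1$, and $w_t=H(4p-t^2)$ for $2\leq t\leq m$. Let $\mathcal C\subset\BF_p^\times$ be the set of residues of $1^2,\dots,m^2$. For $c\in\mathcal C$, let $u_c$ be the sum of the $w_t$ with $t^2\equiv c$. This is a positive element of $\frac16\BZ$, and
\[
\tr\big(T_p\mid S_k(\SL_2(\BZ))\big)\equiv-\sum_{c\in\mathcal C}u_c\,c^{(k-2)/2}\pmod p .
\]

Suppose that none of the given weights carries a $p$-ordinary eigenform. Then the trace vanishes modulo $p$ for $m$ consecutive values of $(k-2)/2$. Since $\#\mathcal C\leq m$, Vandermonde's determinant shows that $u_c\equiv0\bmod p$ for all $c$. Hence $u_c\geq p/6$ for all $c$.

On the other hand, the Kronecker--Hurwitz relation $\sum_{t^2<4p}H(4p-t^2)=2p$ gives $\sum_cu_c<p+1$. If $p\geq17$, then $m\geq8$ and the residues of $1^2,\dots,8^2$ are distinct. So $\sum_cu_c\geq 8p/6>p+1$, a contradiction. If $p=11$, then $u_1=H(43)+1=2$, and if $p=13$, then $u_1=H(51)+1=3$. Neither is divisible by $p$, which is again a contradiction.
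\end{proof}

\subsection{Conclusion}
By \cite[Thm.~2.3]{Saw}, if $S_k(\SL_2(\BZ))$ contains a $p$-ordinary eigenform and $n\geq k-1$, then $\ov M_{1,n}$ is not uniruled in characteristic $p$. Proposition \ref{prop:weights}, applied to the weights $4,6,\dots,2m+2$, provides such a form with $k-1\leq2m+1$. \qed

\end{document}
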